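\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{thm}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Sing}{Sing}
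\begin{document}
\title[Sheaves of differential forms and a question of Langer]{Base loci and
slopes for sheaves of differential forms, and a question of Langer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a complex projective variety of dimension $n\geq 2$. We call $X$
minimal if it has klt singularities and if $K_X$ is nef. In this case $\nu$
denotes the numerical dimension of $K_X$, and $c_1$ and $c_2$ denote the
orbifold Chern classes of $X$ (see \cite{GKPT}). The sheaf of reflexive
$r$-forms is written $\Omega^{[r]}_X$.

There are two classical inequalities between $c_2$ and $c_1^2$ for minimal
varieties. The first one, going back to Miyaoka \cite{Miy}, says that
\begin{equation}\label{miyaoka}
(3c_2-c_1^2)\cdot H_1\cdots H_{n-2}\geq 0
\end{equation}
for all ample divisors $H_i$. The second one, going back to Yau (see
\cite{GKPT} and \cite{GT} for singular varieties), has a better constant but
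allows just one polarization:
\begin{equation}\label{yau}
(2(n+1)c_2-nc_1^2)\cdot K_X^{n-2}\geq 0.
\end{equation}
In 2002 Langer asked whether the constant in (\ref{miyaoka}) improves step by
step when the $H_i$ are replaced by $K_X$, one at a time (\cite{Lan}, Question
5.4). M\"uller restates this as Conjecture $(MY_m)$ in \cite{Mul}. We will show
that the answer is yes.

\begin{theorem}\label{chern}
Let $X$ be minimal, let $2\leq m\leq n$, and let $H_1,\ldots,H_{n-m}$ be ample
divisors. Then
\begin{equation}\label{langer}
(2(m+1)c_2-mc_1^2)\cdot K_X^{m-2}\cdot H_1\cdots H_{n-m}\geq 0.
\end{equation}
For $m<\nu$ the inequality is strict.
\end{theorem}

\begin{example}\label{sharp}
For the product of a compact ball quotient of dimension $m$ with an abelian
variety, (\ref{langer}) is an equality and both of its terms are non-zero. So
none of the constants can be improved.
\end{example}

For $m>\nu$ Theorem \ref{chern} follows from (\ref{miyaoka}). The constant for
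$m=\nu$ is the subject of \cite{Mul}. M\"uller verifies special cases of the
conjecture, proves that
$$
(2(\nu+1)c_2-\nu c_1^2)\cdot(K_X+\epsilon H)^{n-2}\geq 0
$$
for $\nu\geq 2$ and small $\epsilon>0$, and shows that equality characterizes the
varieties in \ref{sharp}, up to quasi-\'etale coverings (see \cite{IMM} for
$\nu=2$, and \cite{IJZ} for (\ref{miyaoka}) in Fujiki's class). Our main concern
is the range $2<m<\nu$. Here, as far as we know, the question was open even for
manifolds with ample canonical bundle. The first instance is the inequality
$(8c_2-3c_1^2)\cdot K_X\cdot H>0$ for canonically polarized fourfolds.

As in \cite{Lan} and \cite{Mul}, the Bogomolov inequality for the Higgs sheaf
$\Omega^{[1]}_X\oplus\sO_X$ reduces \ref{chern} to a bound for the degrees of
subsheaves of $\Omega^{[1]}_X$, and such a bound is conjectured in \cite{Mul},
Section 3. We will obtain it for more cycles than the complete intersections. A
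{\it covering family} of dimension $m$ consists of a projective manifold $Z$, a
generically finite surjection $u:Z\to X$, and a fibration of $Z$ whose general
fibre $Y$ has dimension $m\geq 1$. If $X$ is singular we require that
$u(Y)\cap\Sing X$ has dimension at most $m-2$. Intersection numbers with $Y$ are
computed after pulling back. For $H_i$ very ample, general pencils in the systems
$|H_i|$ give a covering family of class $H_1\cdots H_{n-m}$.

\begin{theorem}\label{slope}
Let $X$ be minimal, let $L\subset\Omega^{[r]}_X$ be a reflexive subsheaf of rank
one, and let $Y$ be the general member of a covering family of dimension $m$. Then
$$
m\cdot c_1(L)\cdot K_X^{m-1}\cdot Y\leq \min\{r,m\}\cdot K_X^m\cdot Y.
$$
This remains true if $K_X$ is replaced by $K_X+A$, for an ample $\Q$-divisor $A$.
In particular, every subsheaf $\sF\neq 0$ of $\Omega^{[1]}_X$ satisfies
$$
\frac{c_1(\sF)\cdot K_X^{m-1}\cdot H_1\cdots H_{n-m}}{\rank\sF}\leq
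\frac{K_X^{m}\cdot H_1\cdots H_{n-m}}{m}.
$$
\end{theorem}

For $m=1$ this is the generic semipositivity theorem of Miyaoka \cite{Miy} and
Campana and P\u aun \cite{CP}, which we will use. For $m=n$ it is the
semistability theorem of Enoki \cite{Eno} and Guenancia \cite{Gue}. Their method,
applied to $K_X+tH$, shows that the polynomial
$$
r\cdot(K_X+tH)^n-n\cdot c_1(L)\cdot(K_X+tH)^{n-1}
$$
is non-negative for $t\geq 0$. By \ref{slope} each of its coefficients is
non-negative.

Our arguments also apply to manifolds which are not minimal. Consider a
distribution of codimension $r$, i.e. a saturated subsheaf $\sG\subset T_X$ of
rank $n-r$. Then $L=\det(T_X/\sG)^\vee$ is a subsheaf of $\Omega^r_X$, and the
canonical class of $\sG$ is $K_\sG=K_X-L$. By \cite{CP} it is pseudo-effective
if $K_X$ is. The next theorem says how large it has to be. The numerical
dimension $\nu(\,\cdot\,)$ is the one of \cite{BDPP}, recalled in Section
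\ref{sectproofs}.

\begin{theorem}\label{addition}
Let $X$ be a projective manifold with $K_X$ pseudo-effective, and let
$L\subset\Omega^r_X$ be an invertible subsheaf.
\begin{enumerate}
\item[i.] One has $\nu(K_X-L)\geq\nu(K_X)-r$.
\item[ii.] For $0\leq s\leq 1$ one has $\vol(K_X-sL)\geq(1-s)^r\cdot\vol(K_X)$.
\end{enumerate}
In particular, every distribution $\sG$ on a manifold of general type satisfies
$\nu(K_\sG)\geq\rank\sG$.
\end{theorem}

Both parts are equalities for the projection from a product of two canonically
polarized manifolds to one factor. Part i) is a numerical analogue of the easy
addition formula for fibrations. However, $\sG$ need not be integrable, and its
singularities are arbitrary.

If $K_X$ and $K_X-L$ are both nef, Theorems \ref{slope} and \ref{addition} follow
from one Monge-Amp\`ere equation on $Y$ (see Section \ref{sectBS}). In general
$K_X-L$ has a base locus, and most of our work goes into bounding it. Let $\sigma$
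be the section of $\Omega^r_X\otimes L^{-1}$ defining the inclusion. For a prime
divisor $E$ on a smooth birational model $\tau:\tilde X\to X$ let $\ell_E(\sigma)$
be the order of vanishing of $\tau^*\sigma$ at the general point of $E$, as a
section of $\Omega^r_{\tilde X}(\log E)\otimes\tau^*L^{-1}$. We write
$\ord_E\|D\|$ for the asymptotic order of vanishing of a divisor $D$ along $E$.

\begin{theorem}\label{baselocus}
Under the assumptions of \ref{addition}, for all prime divisors $E$ over $X$
$$
\ord_E\|K_X-L\|\leq\ord_E\|K_X\|+\ell_E(\sigma).
$$
\end{theorem}

To prove \ref{baselocus} we apply the Bochner formula to $\sigma$, for a metric
with prescribed Ricci curvature in the class of $K_X-L$. Since this class is not
K\"ahler, we work on its Fujita approximations. The error terms are controlled by
their discrepancies, and these are small by a variant of a theorem of Trusiani
\cite{Tru}, shown in Section \ref{sectfujita}. Section \ref{sectmean} contains a
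mean value inequality with a constant independent of the approximation, and
\ref{baselocus} is obtained in Section \ref{sectbase}. The Chern classes only
enter in Section \ref{sectchern}.

\section{Fujita approximations with small discrepancies}\label{sectfujita}

In Sections \ref{sectfujita} to \ref{sectbase} the variety $X$ is non-singular. A
{\it model} is a projective manifold with a birational morphism to $X$. We often
use the same letter for a divisor or a form and for its pullback.

For a big $\Q$-divisor $D$, the number $\ord_E\|D\|$ is the infimum of $\ord_ED'$
over all effective $D'\sim_\Q D$. It only depends on the numerical class of $D$,
is continuous on the big cone, and is zero if $D$ is nef \cite{ELMNP}. For $D$
pseudo-effective one takes the limit of $\ord_E\|D+\epsilon H\|$, with $H$ ample.
If $D$ is big, and if $D\equiv M+N$ on some model, with $M$ nef and $N$ effective,
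it follows that
\begin{equation}\label{ordbound}
\ord_E\|D\|\leq\ord_EN .
\end{equation}
We will also use that a product of nef classes does not decrease if one of the
factors is enlarged by a pseudo-effective class.

\begin{theorem}[Boucksom, Favre and Jonsson \cite{BFJ}]\label{bfj}
The volume is differentiable at each big $\Q$-divisor $D$. There are nef
$\Q$-divisors $M_j$ on models of $X$, with $D-M_j$ effective, such that
$M_j^n\to\vol(D)$ and such that for all divisors $A$ on $X$
$$
n\cdot M_j^{n-1}\cdot A\longrightarrow\frac{d}{dt}\vol(D+tA)\big|_{t=0}.
$$
\end{theorem}

The existence of Fujita approximations with property b) below was conjectured by
Chi Li and proved by Trusiani (\cite{Tru}, Theorem B, with an appendix by
Boucksom), using Jacobian ideals and the base ideals of $D$. We also need
property a), so we give a proof for the multiplier ideals.

\begin{proposition}\label{fujita}
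There is an ample divisor $G$ on $X$ such that for each big $\Q$-divisor $D$, and
for each $k>0$ with $kD$ integral, one finds a model $X_k$ and a decomposition
$$
D+\tfrac1kG=P_k+N_k
$$
on $X_k$, with $P_k$ nef, with $N_k$ effective, and with:
\begin{enumerate}
\item[a.] $\ord_EN_k\leq\ord_E\|D\|$ for all $E$, and $P_k^n\geq\vol(D)$.
\item[b.] $(N_k+K_{X_k/X})\cdot P_k^{n-1}\to 0$ for $k\to\infty$.
\end{enumerate}
Both properties are preserved if $X_k$ is replaced by a higher model.
\end{proposition}

\begin{proof}
The last assertion is clear from the projection formula. Choose $H$ very ample
with $G=K_X+(n+1)H$ ample. Let $\fa=\sJ(\|kD\|)$ be the asymptotic multiplier
ideal and let $W=\sO_X(kD+G)$. By \cite{Laz}, 11.1.8, 11.2.4 and 11.2.13, the
sheaf $\fa\otimes W$ is globally generated, and the base ideal of $|lkD|$ lies in
$\fa^l$ for all $l$. Take a model with $\fa\cdot\sO_{X_k}=\sO_{X_k}(-kN_k)$. Then
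$P_k$ is nef and the first half of a) holds.

If $P$, $Q$ and $A$ are nef and if $Q-P=A+F$ with $F$ effective, then
\begin{equation}\label{telescope}
Q^n-P^n=(A+F)\cdot\sum_{i=0}^{n-1}Q^i\cdot P^{n-1-i}\geq(nA+F)\cdot P^{n-1}.
\end{equation}
For $M_j$ as in \ref{bfj} the divisor $P_k-M_j-\frac1kG=(D-M_j)-N_k$ is effective
by (\ref{ordbound}). Hence
\begin{equation}\label{lowervol}
P_k^n\geq M_j^n+\tfrac nk\,G\cdot M_j^{n-1},
\end{equation}
which gives the second half of a).

\begin{claim}\label{small}
Let $G'$ be an ample $\Q$-divisor on $X$, independent of $k$. If
$0\leq F_k\leq kN_k$ and if $Q_k=P_k+\frac1k(G'+F_k)$ is nef, then
$F_k\cdot P_k^{n-1}\to 0$.
\end{claim}

In fact, $Q_k\leq D+\frac1k(G+G')$ and $G'\cdot P_k^{n-1}\geq G'\cdot M_j^{n-1}$.
So (\ref{telescope}) and (\ref{lowervol}) give
$$
\vol\big(D+\tfrac1k(G+G')\big)\geq Q_k^n\geq M_j^n+\tfrac nk(G+G')\cdot M_j^{n-1}
+\tfrac1kF_k\cdot P_k^{n-1}.
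$$
Letting $j$ go to infinity, one bounds $F_k\cdot P_k^{n-1}$ by the difference
between a difference quotient of the volume and its derivative. By \ref{bfj} this
tends to zero, as claimed.

Choose first $G'$ with $D+G'$ nef, and $F_k=N_k$. Then
$$
Q_k=(1-\tfrac1k)P_k+\tfrac1k(D+\tfrac1kG+G')
$$
is nef, and therefore $N_k\cdot P_k^{n-1}\to 0$.

For the discrepancies write the sheaf of $1$-jets of $W$ as $\sE\otimes W$, where
$\sE$ is an extension of $\sO_X$ by $\Omega^1_X$. The sheaf $(\wedge^n\sE)^\vee$ is
an extension of $\wedge^nT_X$ by $\wedge^{n-1}T_X$. By Castelnuovo-Mumford
regularity there is a very ample $G''$, independent of $k$, for which
$(\wedge^n\sE)^\vee(G'')$ is globally generated. Let $\fb$ be the ideal generated
by the coefficients of all $j^1s_1\wedge\cdots\wedge j^1s_n$, for
$s_i\in V=H^0(X,\fa\otimes W)$. Then $(\fa^n+\fb)\otimes W^n(G'')$ is globally
generated. Blowing up further we may assume that
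$(\fa^n+\fb)\cdot\sO_{X_k}=\sO_{X_k}(-C)$. So \ref{small} applies to
$$
G'=\tfrac1nG''\mbox{ \ \ and \ \ }F_k=kN_k-\tfrac1nC .
$$

Let $E\subset X_k$ be an exceptional prime divisor with $E\cdot P_k^{n-1}>0$. The
morphism defined by $V$ is generically finite on $E$. In particular it does not
factor through $X$ near the general point of $E$, and $v=\ord_E\fa$ is positive.
For general $s_1,\ldots,s_n\in V$ the section $s_1$ has order $v$ along $E$, and
the quotients $s_2/s_1,\ldots,s_n/s_1$ restrict to algebraically independent
functions on $E$. After trivializing $W$ locally on $X$, the form
$$
ds_1\wedge\cdots\wedge ds_n=s_1^n\cdot\frac{ds_1}{s_1}\wedge
d\Big(\frac{s_2}{s_1}\Big)\wedge\cdots\wedge d\Big(\frac{s_n}{s_1}\Big)
$$
vanishes along $E$ to the order $nv-1$, exactly. On the other hand, it is the
product of an element of $\fb$ with a local generator of $\Omega^n_X$. Thus
$\ord_EC\leq nv-1-\ord_EK_{X_k/X}$, or equivalently
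$\ord_EK_{X_k/X}+1\leq n\cdot\ord_EF_k$. Summing over $E$ one finds
$$
0\leq K_{X_k/X}\cdot P_k^{n-1}\leq n\cdot F_k\cdot P_k^{n-1}\longrightarrow 0 .
\qedhere
$$
\end{proof}

\section{A mean value inequality on varying models}\label{sectmean}

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and curvature forms are
normalized to represent first Chern classes. For a K\"ahler form $\theta$ let
$\Delta_\theta=\tr_\theta dd^c$, and let $\mu_\theta$ be the probability measure
proportional to $\theta^n$. By Yau's theorem \cite{Yau} each smooth positive
probability measure is equal to $\mu_\theta$ for exactly one $\theta$ in a given
K\"ahler class. We need the following form of Ko\l odziej's estimate.

\begin{theorem}[Guedj and Lu \cite{GL}, Theorem A]\label{gl}
Let $\theta_1$ and $\theta=\theta_1+dd^c\varphi$ be K\"ahler forms on a compact
manifold of dimension $n$. Assume that $\int|v|^{n+1}d\mu_\theta\leq A$ for all
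$\theta_1$-psh functions $v$ with $\sup v=0$. Then $\osc\varphi$ is bounded by a
constant depending only on $n$ and $A$.
\end{theorem}

Let us say that $\theta$ has {\it property} $(M)$ if $\osc v\leq M$ for all
K\"ahler forms $\theta+dd^cv$ with $(\theta+dd^cv)^n=g\cdot\theta^n$ and
$\|g\|_{L^2(\mu_\theta)}\leq 2$. The use of an auxiliary Monge-Amp\`ere equation
in the next lemma follows Guo, Phong and Sturm \cite{GPS}. We have to allow an
error term which is only small in $L^1$.

\begin{lemma}\label{degiorgi}
Let $\theta$ have property $(M)$. Let $w$ be a continuous function with values in
$[-\infty,\infty)$, smooth where it is finite, and satisfying there
$\Delta_\theta w\geq-n-f$. Here $f\geq 0$ is smooth and
$\int f\,d\mu_\theta\leq\eta$, for some $\eta>0$. If
$\mu_\theta\{w>s_0\}\leq 4^{-n}$, then
$$
\mu_\theta\{w>s_0+c_nM\}\leq\eta,
$$
for a constant $c_n$ depending only on $n$.
\end{lemma}

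\begin{proof}
For $s\geq s_0$ write $S=\{w>s\}$, $a=a(s)=\mu_\theta(S)$ and $h=\max\{w-s,0\}$.
Assume that $a>\eta$. In the sense of distributions
$\Delta_\theta h\geq-(n+f)\cdot 1_S$.

Let $g>0$ be smooth, with mean $1$ and with $\|g\|_{L^2}\leq 2$. Solve
$(\theta+dd^cv)^n=g\theta^n$ with $-M\leq v\leq 0$. The inequality between the
arithmetic and the geometric mean gives $\Delta_\theta v\geq n(g^{1/n}-1)$, hence
$$
n\int h\,(g^{1/n}-1)\,d\mu_\theta\leq\int v\,\Delta_\theta h\,d\mu_\theta
\leq M(na+\eta)\leq 2nMa .
$$
By approximation the inequality between the outer terms holds for
$g=1-a^{1/2}+a^{-1/2}1_S$. On $S$ one has $g^{1/n}\geq a^{-1/2n}\geq 2$. So for
all $t>0$
$$
t\cdot a(s+t)\leq\int h\,d\mu_\theta\leq 4M\cdot a(s)^{1+1/2n}.
$$
Put $s_{j+1}=s_j+4M\cdot 2^{-j/2n}$. By induction, for each $j$ either
$a(s_j)\leq\eta$ or $a(s_j)\leq 2^{-j}4^{-n}$. The lemma follows with
$c_n=4\sum_{j\geq 0}2^{-j/2n}$.
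\end{proof}

\begin{lemma}\label{uniform}
Fix a K\"ahler form $\kappa$ on $X$ and a probability measure $\mu_0$ on $X$ with
a density in $L^p$, for some $p>1$. There is a constant $M$, depending only on
these data, with the following property.

Let $X'$ be a model, and let $P$ be an ample and $N$ an effective $\Q$-divisor on
$X'$. Assume that $P+N$ is represented by the pullback of a smooth closed form
$\alpha\leq\kappa$ on $X$. Let $\theta_\epsilon\in c_1(P)$ be K\"ahler forms, such
that the densities of $\mu_{\theta_\epsilon}$ converge to the one of $\mu_0$ in
$L^{p'}(X')$, for some $p'>1$. Then $\theta_\epsilon$ has property $(M)$ for all
small $\epsilon$. Moreover the potentials of these $\theta_\epsilon$ with respect
to a fixed form in $c_1(P)$ have bounded oscillation.
\end{lemma}

\begin{proof}
The point is to find a good reference form. Choose a smooth form $\Theta$ and a
function $\rho$ on $X'$ with $dd^c\rho=[N]-\Theta$, and put
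$\xi=\alpha-\Theta\in c_1(P)$. If $\varphi$ is $\xi$-psh, then $\varphi+\rho$ is
$\alpha$-psh on $X'$, hence the pullback of a $\kappa$-psh function on $X$.

Let $\varphi^*$ be the upper semicontinuous regularization of the supremum of all
$\xi$-psh functions $\varphi$ with $\varphi+\rho\leq 0$. These functions are
uniformly bounded from above, since their means are. So $\varphi^*$ is $\xi$-psh
and $\varphi^*+\rho\leq 0$. As $P$ is ample, $\varphi^*$ is a decreasing limit of
smooth strictly $\xi$-psh functions \cite{BK}. By compactness one of them, say
$\varphi_1$, satisfies $\varphi_1+\rho\leq 1$. Put $\theta_1=\xi+dd^c\varphi_1$.

Let $v$ be $\theta_1$-psh with $\sup v=0$, and let $c=\sup(\varphi_1+v+\rho)$. Then
$\varphi_1+v-c\leq\varphi^*\leq\varphi_1$, hence $c\geq 0$. The function
$\psi=\varphi_1+v+\rho-c$ is $\kappa$-psh on $X$ with supremum zero, and
$$
0\geq v=\psi+c-(\varphi_1+\rho)\geq\psi-1 .
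$$
Normalized quasi-psh functions for a fixed form are bounded in every $L^q$, for
$q<\infty$. Applied on $X$, this gives $\int|v|^{2n+2}d\mu_0\leq A$, with $A$
depending only on $\kappa$ and $\mu_0$. Applied on $X'$, it then gives
$\int|v|^{2n+2}d\mu_{\theta_\epsilon}\leq A+1$ for all $v$, once $\epsilon$ is
small. For $\|g\|_{L^2}\leq 2$ one obtains
$$
\int|v|^{n+1}g\,d\mu_{\theta_\epsilon}\leq 2\sqrt{A+1}.
$$
By \ref{gl} the $\theta_1$-potentials for the measures $\mu_{\theta_\epsilon}$ and
$g\mu_{\theta_\epsilon}$ both have an oscillation bounded in terms of $n$ and $A$.
The same then holds for their difference.
\end{proof}

\section{The base locus of $K_X-L$}\label{sectbase}

\begin{theorem}[Campana and P\u aun \cite{CP}]\label{cp}
Let $B$ be a reduced simple normal crossing divisor on the projective manifold
$X$, with $K_X+B$ pseudo-effective. Then each torsion free quotient of a tensor
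power of $\Omega^1_X(\log B)$ has a pseudo-effective determinant.
\end{theorem}

For an invertible subsheaf $L\subset\Omega^r_X$ the wedge product gives a non-zero
map $\Omega^{n-r}_X(\log B)\to\sO_X(K_X+B-L)$. So in the situation of \ref{cp}
\begin{equation}\label{psef}
K_X+B-L\mbox{ \ is pseudo-effective.}
\end{equation}
In order to cover singular varieties later on, we allow a boundary.

\begin{assumption}\label{assumption}
$X$ is a projective manifold, and $\Delta$ is a simple normal crossing
$\Q$-divisor with coefficients in $[0,1)$. Moreover $L$ is an invertible sheaf,
$\sigma$ is a non-zero section of $\Omega^r_X\otimes L^{-1}$, and both
$K=K_X+\Delta$ and $D=K-L$ are big.
\end{assumption}

\begin{proposition}\label{base}
Under Assumption \ref{assumption}, for all prime divisors $E$ over $X$
$$
\ord_E\|D\|\leq\ord_E\|K\|+\ell_E(\sigma).
$$
\end{proposition}

\begin{proof}
Fix an effective $R\sim_\Q K$. We have to show that
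$\ord_E\|D\|\leq\ord_ER+\ell_E(\sigma)$. Let $b_E$ be the order of $\sigma$ along
$E$ as an ordinary form, without logarithmic poles. In Steps 1 to 4 we prove the
weaker bound
\begin{equation}\label{weak}
\ord_E\|D\|\leq\ord_ER+b_E+1 .
\end{equation}
We may assume that the left hand side is positive, and we fix a number $a$ with
$0<a<\ord_E\|D\|$.

For some $q>0$ there is a rational $q$-canonical form $\Omega$ with divisor
$q(R-\Delta)$. Let $\mu_0$ be the probability measure proportional to
$|\Omega|^{2/q}$. Its density lies in $L^p$ for some $p>1$. Choose a smooth metric
on $L$ with curvature $\Theta_L$, a function $\rho_R\leq 0$ with
$dd^c\rho_R=[R]-\Theta_R$ and $\Theta_R$ smooth, and a K\"ahler form
$\omega_G\in c_1(G)$, for $G$ as in \ref{fujita}. The form
$$
\alpha=\Theta_R-\Theta_L+\tfrac1k\omega_G
$$
represents $D+\frac1kG$, and $\alpha\leq\kappa$ for one K\"ahler form $\kappa$ and
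all $k$. A constant will be called {\it uniform} if it only depends on the choices
made so far.\\

\noindent{\bf Step 1.} The metrics.

Let $\eta>0$ be given. By \ref{fujita} there is some $k$ with
$\ord_E\|D+\frac1kG\|>a$ and with $n(N_k+K_{X_k/X})\cdot P_k^{n-1}<\eta P_k^n$. We
may assume that $X'=X_k$ is a log resolution of $(X,\Delta)$. Since $P_k$ is nef
and big, it becomes ample after subtracting an arbitrarily small multiple of a
suitable effective divisor. So on $X'$ we find $D+\frac1kG=P+N$, with $P$ ample,
$N$ effective, and
\begin{equation}\label{choice}
n(N+K_{X'/X})\cdot P^{n-1}<\eta P^n,\quad P^n\geq\tfrac12\vol(D),\quad\ord_EN>a .
\end{equation}
The last inequality follows from (\ref{ordbound}).

We smooth the divisors as in \cite{Gue}. Let $B_i=\{s_i=0\}$ be the prime divisors
on $X'$ occurring in $\Delta$, $R$, $N$ or $K_{X'/X}$. Choose metrics with
$|s_i|\leq 1$ and with curvature $\Theta_i$. For $C=\sum c_iB_i$ write
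\begin{gather*}
\rho_\epsilon(C)=\sum c_i\log(|s_i|^2+\epsilon),\qquad\Theta(C)=\sum c_i\Theta_i,\\
\Theta_\epsilon(C)=\Theta(C)+dd^c\rho_\epsilon(C).
\end{gather*}
For $\epsilon>0$ one has
$\Theta_\epsilon(B_i)\geq\frac{\epsilon}{|s_i|^2+\epsilon}\Theta_i$. Hence there
is a K\"ahler form $\gamma$ on $X'$, independent of $\epsilon$, such that
\begin{equation}\label{almostpos}
\Theta_\epsilon(C)\geq-\gamma_\epsilon\mbox{ \ \ for \ \ }
\gamma_\epsilon=\sum_i\frac{\epsilon}{|s_i|^2+\epsilon}\cdot\gamma,
\end{equation}
whenever $C$ is one of the effective divisors $\Delta$, $R$, $N$ or $K_{X'/X}$ on
$X'$.

The divisor $\Delta'=\Delta-R-K_{X'/X}$ on $X'$ has coefficients smaller than one,
and its positive part has normal crossings. We have
$\mu_0=e^{-\rho_0(\Delta')}dV$, where $dV$ is a smooth volume form on $X'$ with
Ricci form $\Theta(\Delta')$. Let $\theta=\theta_\epsilon\in c_1(P)$ be the
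K\"ahler form with $\mu_\theta$ proportional to $e^{-\rho_\epsilon(\Delta')}dV$.
Then
$$
\Ric\theta=\Theta_\epsilon(\Delta)-\Theta_\epsilon(R+K_{X'/X}),
$$
and $\mu_\theta\to\mu_0$ in some $L^{p'}(X')$ with $p'>1$, by dominated
convergence. By \ref{uniform}, for small $\epsilon$ the form $\theta$ has property
$(M)$ with a uniform $M$, and its potentials are bounded independently of
$\epsilon$. The Chern-Levine-Nirenberg inequality (see \cite{GZ}) then bounds
$\int(-\log|s_i|^2)\,\gamma\wedge\theta^{n-1}$. Since
$$
\frac{\epsilon}{|s_i|^2+\epsilon}\leq\sqrt\epsilon+\frac{2\log|s_i|^2}{\log\epsilon},
$$
we conclude that
\begin{equation}\label{cln}
\int\gamma_\epsilon\wedge\theta_\epsilon^{n-1}\longrightarrow 0
\mbox{ \ \ for \ \ }\epsilon\to 0 .
\end{equation}

\noindent{\bf Step 2.} The Bochner inequality.

Write $\theta+\Theta(N)=\alpha+dd^c\varphi$ and $\psi=\varphi+\rho_0(N)$,
normalized by $\sup\psi=0$. Then $\alpha+dd^c\psi=\theta+[N]$, so $\psi$ is a
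$\kappa$-psh function on $X$. Consider
$$
w_0=\log|\sigma|^2_\theta+\rho_R-\psi\mbox{ \ \ and \ \ }
w=w_0+\rho_\epsilon(R-N)-\rho_0(R-N).
$$
The function $w-\log|\sigma|^2_\theta$ extends to a smooth function on $X'$, with
$$
dd^c(w-\log|\sigma|^2_\theta)=\Theta_\epsilon(R-N)-\Theta_L+\tfrac1k\omega_G-\theta .
$$
By (\ref{almostpos}) the form $\beta=\Theta_\epsilon(R+K_{X'/X})+3\gamma_\epsilon$
is semipositive, and $\Ric\theta\geq-\beta$. So each sum of $r$ eigenvalues of
$\Ric\theta$ is at least $-\tr_\theta\beta$. As $\theta$ is K\"ahler, these sums
are the eigenvalues of the mean curvature of $\wedge^rT_{X'}$. Where $\sigma\neq 0$,
the Bochner formula gives
$$
\Delta_\theta\log|\sigma|^2_\theta\geq\tr_\theta\Theta_L-\tr_\theta\beta .
$$
Adding up, the contributions of $L$ and $R$ cancel, and we obtain
$$
\Delta_\theta w\geq-n-f\mbox{ \ \ for \ \ }
f=\tr_\theta\big(\Theta_\epsilon(N+K_{X'/X})+3\gamma_\epsilon\big)\geq 0 .
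$$
By (\ref{choice}) and (\ref{cln}) one has $\int f\,d\mu_\theta\leq\eta$ for small
$\epsilon$.\\

\noindent{\bf Step 3.} There is a uniform constant $C_0$ such that for small
$\epsilon$
\begin{equation}\label{upper}
\mu_0\{w_0>C_0\}\leq 3\eta .
\end{equation}

The class $[\kappa]-P$ is pseudo-effective. So for some uniform $C$
$$
\int|\sigma|^2_\theta\,d\mu_\theta\leq C\cdot\frac{[\kappa]^r\cdot P^{n-r}}{P^n}
\leq\frac{2C\cdot[\kappa]^n}{\vol(D)} .
$$
The integral $\int|\psi|\,d\mu_0$ has a uniform bound, and as in the proof of
\ref{uniform} so has $\int|\psi|\,d\mu_\theta$ for small $\epsilon$. Finally
$w-w_0$ tends to zero locally uniformly outside of the $B_i$, hence
$\mu_\theta\{|w-w_0|>1\}\to 0$. Since $\rho_R\leq 0$, Chebyshev's inequality
provides a uniform $s_0$ with $\mu_\theta\{w>s_0\}\leq 4^{-n}$ for small $\epsilon$.
By \ref{degiorgi}, $\mu_\theta\{w>s_0+c_nM\}\leq\eta$. As $\mu_\theta\to\mu_0$ in
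$L^1$, we get (\ref{upper}) with $C_0=s_0+c_nM+1$.\\

\noindent{\bf Step 4.} The proof of (\ref{weak}).

Independently of $\eta$, fix a model $\tilde X$ containing $E$, a K\"ahler form
$\tilde\kappa$ on $\tilde X$, and a small coordinate polydisc $U$ around a general
point of $E=\{z_1=0\}$. We may assume that $U\setminus E$ embeds in $X$, that it
misses $R$ and $\Delta$, and that $z_1^{-b_E}\sigma$ has no zero on $\bar U$. Let
$U_\lambda$ be the part of $U$ where $\lambda<|z_1|<2\lambda$. Its volume is of the
order $\lambda^2$. Below, $C$ denotes constants independent of $\eta$, $\epsilon$
and $\lambda$.

We regard $\theta$ as a K\"ahler form on a Zariski open subset of $\tilde X$.
Computing on a common model,
$$
\int\theta^r\wedge\tilde\kappa^{n-r}=P^r\cdot[\tilde\kappa]^{n-r}
\leq[\kappa]^r\cdot[\tilde\kappa]^{n-r}.
$$
Hence on a subset $U'_\lambda\subset U_\lambda$ of at least half the volume, each
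product of $r$ eigenvalues of $\theta$ with respect to $\tilde\kappa$ is at most
$C\lambda^{-2}$. There
$$
|\sigma|^2_\theta\geq C^{-1}\lambda^{2b_E+2}.
$$
Let $\phi$ be a potential for $\kappa$ near $\bar U$. Since $\ord_EN>a$, the
function $\psi+\phi-a\log|z_1|^2$ is psh. As $\psi\leq 0$, the maximum principle in
the variable $z_1$ gives $\psi\leq a\log|z_1|^2+C$ on $U$. Altogether
$$
w_0\geq 2(b_E+1+\ord_ER-a)\cdot\log\lambda-C\mbox{ \ \ on \ \ }U'_\lambda .
$$
The measure $\mu_0(U'_\lambda)$ has a positive lower bound depending only on
$\lambda$. Given $\lambda$, choose $3\eta$ smaller than this bound. Then
(\ref{upper}) implies that
$$
2(b_E+1+\ord_ER-a)\cdot\log\lambda\leq C+C_0 .
$$
This holds for all small $\lambda$, so $a\leq b_E+1+\ord_ER$, and (\ref{weak})
follows.\\

\noindent{\bf Step 5.} Passing to the logarithmic order.

Take algebraic local coordinates $z_1,\ldots,z_n$ at a general point of
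$E=\{z_1=0\}$, and let $E_j$ be the divisor $\{x=0\}$ in the chart $z_1=x^jy$,
$z_2=x$. Then
$$
\ord_{E_j}\|D\|\geq j\cdot\ord_E\|D\|\mbox{ \ \ and \ \ }\ord_{E_j}R=j\cdot\ord_ER .
$$
Because of $\frac{dz_1}{z_1}=j\frac{dx}{x}+\frac{dy}{y}$ and
$dz_2=x\frac{dx}{x}$, the pullback of $\Omega^r(\log E)$ contains
$x\cdot\Omega^r(\log E_j)$ at the general point of $E_j$. Since
$z_1^{-\ell_E(\sigma)}\sigma$ is part of a local basis of $\Omega^r(\log E)$, we get
$$
b_{E_j}\leq\ell_{E_j}(\sigma)\leq j\cdot\ell_E(\sigma)+1 .
$$
It remains to apply (\ref{weak}) to $E_j$, to divide by $j$, and to let $j$ go to
infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{baselocus}]
Let $\Delta$ be a general effective $\Q$-divisor with small coefficients and with
$\Delta\sim_\Q\epsilon H$, for $H$ ample. By (\ref{psef}), for $B=0$, Assumption
\ref{assumption} holds. Apply \ref{base} and let $\epsilon$ go to zero.
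\end{proof}

\section{A numerical form of the Bogomolov-Sommese theorem}\label{sectBS}

An invertible sheaf of logarithmic $r$-forms has Kodaira dimension at most $r$. The
next proposition turns this into an inequality between intersection numbers. Its
proof combines the integration by parts in \cite{Dem} with a Monge-Amp\`ere
equation, used in a way similar to \cite{Pop}.

\begin{proposition}\label{BS}
Let $Y$ be a projective manifold of dimension $m$, let $B$ be a reduced simple
normal crossing divisor, and let $\sigma$ be a non-zero section of
$\Omega^r_Y(\log B)\otimes L^{-1}$, for an invertible sheaf $L$. Let $P$ and $Q$ be
nef $\Q$-divisors with
$$
Q-P\equiv t(L-B'),
$$
where $t>0$ is rational and $B'$ is an effective $\Q$-divisor supported in $B$. Then
$$
m\cdot(Q-P)\cdot Q^{m-1}\leq r\cdot Q^m .
$$
\end{proposition}

\begin{proof}
We have to show that $mP\cdot Q^{m-1}\geq(m-r)Q^m$, so we may assume that $r<m$.
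Add the same small ample divisor to $P$ and $Q$, and then add a much smaller
multiple $\delta B$ to $B'$ and $t\delta B$ to $P$. By continuity we are reduced
to the case where $P$ and $Q$ are ample, and where $B'=\sum b_iB_i$ with $b_i>0$ for
all components $B_i=\{s_i=0\}$ of $B$.

Choose K\"ahler forms $\theta\in c_1(P)$ and $\omega_0\in c_1(Q)$, metrics on the
$\sO_Y(B_i)$ with curvature $\Theta_i$, and a metric on $L$ with curvature
$t^{-1}(\omega_0-\theta)+\sum b_i\Theta_i$. Using the latter to pair the values of
$\sigma$, define on $Y\setminus B$
$$
\Phi=\prod|s_i|^{2b_i}\cdot i^{r^2}\{\sigma,\sigma\}\mbox{ \ \ and \ \ }
\mu=\Phi\wedge\theta^{m-r}.
$$
Since the $b_i$ are positive, $\mu$ is a non-zero measure with a density in $L^p$,
for some $p>1$.

Let $\omega=\omega_0+t\,dd^cu$ be any K\"ahler form in $c_1(Q)$. Locally on
$Y\setminus B$ one has $e^u\Phi=e^\phi\,i^{r^2}\sigma\wedge\bar\sigma$, with
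$dd^c\phi=t^{-1}(\omega-\theta)$. For $\tau=\partial\sigma+\partial\phi\wedge\sigma$
one computes
$$
dd^c(e^u\Phi)=t^{-1}(\omega-\theta)\wedge e^u\Phi+
\tfrac1{2\pi}e^\phi\,i^{(r+1)^2}\tau\wedge\bar\tau .
$$
We multiply this by $\chi_j\theta^{m-r-1}$ and integrate. Here
$\chi_j=\chi(-j^{-1}\sum\log|s_i|^2)$, for a smooth function $0\leq\chi\leq 1$ which
is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. In a logarithmic frame the
coefficients of $dd^c\chi_j$ are $O(1/j)$, and those of $\Phi$ are
$O(\prod|s_i|^{2b_i})$. So by Stokes' theorem the left hand side tends to zero. The
term with $\tau$ is non-negative, hence
\begin{equation}\label{stokes}
\int a\cdot e^u\mu\leq\int e^u\mu\mbox{ \ \ for \ \ }
a=\frac{\Phi\wedge\omega\wedge\theta^{m-r-1}}{\Phi\wedge\theta^{m-r}} .
\end{equation}

At a point where $\sigma\neq 0$ diagonalize $\omega$ with respect to $\theta$, with
eigenvalues $\lambda_1,\ldots,\lambda_m$, and write $\sigma=\sum\sigma_Idz_I$. Then
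$a$ is the average of the numbers $a_I=\frac1{m-r}\sum_{j\notin I}\lambda_j$ with
weights $|\sigma_I|^2$. For an index set $I$ with $a_I\leq a$ one finds
\begin{equation}\label{harmonic}
\tr_\omega\theta\geq\sum_{j\notin I}\frac1{\lambda_j}\geq\frac{m-r}{a}
\geq(m-r)(2-a).
\end{equation}

Now let $\mu_\epsilon$ be smooth positive volume forms converging to $\mu$ in $L^p$.
By the theorem of Aubin and Yau \cite{Yau} we can choose $u=u_\epsilon$ with
$\omega^m=e^u\mu_\epsilon$. Since $\int e^u\mu_\epsilon=Q^m$, Jensen's inequality
bounds $\int u\,\mu_\epsilon$ from above. As $u-\sup u$ is bounded in every $L^q$,
it follows that $\sup u_\epsilon$ is bounded from above. Therefore both
$\int e^u\mu$ and $\int e^u\mu'_\epsilon$ converge to $Q^m$, where
$\mu'_\epsilon=\min\{\mu,\mu_\epsilon\}$. By (\ref{harmonic}) and (\ref{stokes})
$$
mP\cdot Q^{m-1}=\int\tr_\omega\theta\cdot e^u\mu_\epsilon
\geq\int\tr_\omega\theta\cdot e^u\mu'_\epsilon
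\geq(m-r)\Big(2\int e^u\mu'_\epsilon-\int e^u\mu\Big),
$$
and the right hand side converges to $(m-r)Q^m$.
\end{proof}

\section{The proof of Theorems \ref{slope} and \ref{addition}}\label{sectproofs}

By \ref{base} the fixed part of $K-L$ is small enough to be absorbed by logarithmic
poles. This is just what is needed to apply \ref{BS}.

\begin{proposition}\label{combined}
Under Assumption \ref{assumption} write $K\equiv Q+R$ on some model, with $Q$ nef
and $R$ effective. Let $D+\frac1kG=P_k+N_k$ be as in \ref{fujita}, and put
$Q_k=Q+\frac1kG$. Then for the general member $Y$ of a covering family of dimension
$m$:
\begin{enumerate}
\item[a.] $m\cdot(L-R)\cdot Q^{m-1}\cdot Y\leq\min\{r,m\}\cdot Q^m\cdot Y$.
\item[b.] $\big((1-s)Q_k+sP_k\big)^m\cdot Y\geq(1-s)^r\cdot Q^m\cdot Y$ for
$0\leq s\leq 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a model $X'$ on which all these divisors are defined and on which $N_k+R$ is
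supported in a simple normal crossing divisor $B=\sum B_i$. For
$L'=L+\sum\ell_{B_i}(\sigma)B_i$ the form $\sigma$ is a section of
$\Omega^r_{X'}(\log B)\otimes L'^{-1}$. By \ref{fujita}, a), by \ref{base} and by
(\ref{ordbound})
$$
\ord_{B_i}N_k\leq\ord_{B_i}\|D\|\leq\ord_{B_i}R+\ell_{B_i}(\sigma).
$$
Hence for some effective $B'$, supported in $B$,
$$
Q_k-P_k\equiv L+N_k-R=L'-B' .
$$

After blowing up the total space $Z$ of the family, it maps to $X'$ and the
preimage $B_Z$ of $B$ has simple normal crossings. On the general fibre
$\Omega^1_Z(\log B_Z)|_Y$ is an extension of $\Omega^1_Y(\log B_Z|_Y)$ by a trivial
sheaf. So the pullback of $\sigma$ induces a non-zero section of
$\Omega^{r'}_Y(\log B_Z|_Y)\otimes L'^{-1}$, for some $r'\leq\min\{r,m\}$.

For $s<1$ rational, \ref{BS} applies to the nef divisors $Q(s)=(1-s)Q_k+sP_k$ and
$P_k$, with $t=1-s$. We obtain
\begin{equation}\label{ode}
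m(1-s)\cdot(Q_k-P_k)\cdot Q(s)^{m-1}\cdot Y\leq\min\{r,m\}\cdot Q(s)^m\cdot Y .
\end{equation}
For a) take $s=0$, drop the non-negative term $N_k\cdot Q_k^{m-1}\cdot Y$, and let
$k$ go to infinity. For b) note that by (\ref{ode}) the function
$(1-s)^{-r}Q(s)^m\cdot Y$ is non-decreasing on $[0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope}]
It is enough to treat $K_X+A$, since $A$ may tend to zero. Let $\pi:\tilde X\to X$ be
a resolution which is an isomorphism over the smooth locus, and for which
$B=\pi^{-1}(\Sing X)$ is a simple normal crossing divisor. Write
$$
K_{\tilde X}+\Delta_0\sim_\Q\pi^*K_X+R,
$$
with $\Delta_0$ and $R$ effective and supported in $B$, and with
$\lfloor\Delta_0\rfloor=0$. In particular $K_{\tilde X}+B$ is pseudo-effective.
Adding to $\Delta_0$ a general $\Q$-divisor in the class of $\pi^*A$, we get a
boundary $\Delta$ as in \ref{assumption} with
$$
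K_{\tilde X}+\Delta\sim_\Q Q+R\mbox{ \ \ for \ \ }Q=\pi^*(K_X+A).
$$
Extend $L$ from the smooth locus to an invertible subsheaf $L_1$ of
$\Omega^r_{\tilde X}$, and put $\tilde L=L_1(-B)$. By (\ref{psef}) the divisor
$K_{\tilde X}+\Delta-\tilde L$ is big. So \ref{combined}, a), applies to
$\tilde X$ and $\tilde L$. By the condition on $u(Y)\cap\Sing X$, each component of
$B$ has intersection number zero with $Q^{m-1}\cdot Y$. Therefore
$$
(\tilde L-R)\cdot Q^{m-1}\cdot Y=c_1(L)\cdot(K_X+A)^{m-1}\cdot Y,
$$
and the first inequality follows. For the second one take $L=\det\sF$.
\end{proof}

Fix a very ample divisor $H$. The numerical dimension $\nu(D)$ of a pseudo-effective
divisor is the largest $m$ for which the positive product $\langle D^m\rangle$ is
non-zero \cite{BDPP}. This means that there is some $c>0$ such that, for every ample
$\Q$-divisor $A$, one finds a nef $\Q$-divisor $Q$ on a model with $D+A-Q$ effective
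and with $Q^m\cdot H^{n-m}\geq c$.

\begin{proof}[Proof of Theorem \ref{addition}]
Let $A$ be a small ample $\Q$-divisor. By (\ref{psef}), Assumption \ref{assumption}
holds for a general $\Delta\sim_\Q A$. For $Q$ as in \ref{combined} the class
$$
K_X+A+\tfrac1kG-sL-\big((1-s)Q_k+sP_k\big)\equiv(1-s)R+sN_k
$$
is effective. So \ref{combined}, b), for $m=n$ gives
$$
\vol(K_X+A+\tfrac1kG-sL)\geq(1-s)^rQ^n .
$$
By \ref{bfj} we can choose $Q^n$ arbitrarily close to $\vol(K_X+A)$, and ii) follows
from the continuity of the volume.

For i) we may assume that $m=\nu(K_X)>r$. Choose $Q$ with $Q^m\cdot H^{n-m}\geq c$.
Both $P_k$ and $Q_k$ are bounded by a fixed multiple of $H$, in the order given by
the pseudo-effective cone. For $x=1-s$ we get from \ref{combined}, b),
$$
c\,x^r\leq(P_k+xQ_k)^m\cdot H^{n-m}\leq C\big(P_k^{m-r}\cdot H^{n-m+r}+x^{r+1}\big),
$$
with a constant $C\geq c$ independent of $A$, $k$ and $x$. Taking $x=c/2C$ one finds
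a positive lower bound for $P_k^{m-r}\cdot H^{n-m+r}$, independent of $A$ and $k$.
Since $K_X-L+A+\frac1kG-P_k$ is effective, $\nu(K_X-L)\geq m-r$.
\end{proof}

\section{Higgs bundles and Chern classes}\label{sectchern}

The passage from slopes to Chern classes is due to Miyaoka \cite{Miy} and Langer
\cite{Lan}, and it is carried out for klt varieties in \cite{Mul}. We include the
argument in the form needed here. It rests on two known results.

The first one is the Mehta-Ramanathan theorem for normal varieties (see \cite{Miy}).
The Harder-Narasimhan filtration of a torsion free sheaf with respect to ample
divisors $A_1,\ldots,A_{n-1}$ restricts to the Harder-Narasimhan filtration on a
general complete intersection curve of suitable high multiples of the $A_i$.

The second one is Simpson's inequality \cite{Sim}. On a smooth projective surface, a
torsion free Higgs sheaf $\sW$ which is stable for an ample divisor satisfies
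\begin{equation}\label{simpson}
2c_2(\sW)-c_1(\sW)^2\geq-\frac{c_1(\sW)^2}{\rank\sW}.
\end{equation}
(The torsion free case follows from the locally free one by taking double duals.)

\begin{lemma}\label{higgs}
Let $X$ be minimal, let $A$ be an ample $\Q$-divisor, and let $\beta$ be a product of
$n-2$ ample $\Q$-divisors. Write $\deg\sF=c_1(\sF)\cdot A\cdot\beta$. Assume that for
some $\lambda\geq 0$ all subsheaves $\sF\subset\Omega^{[1]}_X$ satisfy
$\deg\sF\leq(\rank\sF+1)\lambda$. Then
$$
(2c_2-c_1^2)\cdot\beta\geq-\lambda\cdot\frac{K_X\cdot A\cdot\beta}{A^2\cdot\beta}.
$$
\end{lemma}

\begin{proof}
By (\ref{psef}), applied on a resolution, all quotients of $\Omega^{[1]}_X$ have
non-negative degree. Let $C\subset S\subset X$ be a general complete intersection
curve and surface of high degree, with classes proportional to $A\cdot\beta$ and
$\beta$, such that the Mehta-Ramanathan theorem holds for $\Omega^{[1]}_X$ and $C$.

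Near $S$ the variety $X$ has quotient singularities, and the preimages of $S$ in the
smooth local charts are smooth. There is a finite covering of $S$ which locally
factors through these preimages (see \cite{GKPT}, Section 3). Let $g:T\to S$ be a
resolution of this covering. The cotangent sheaves of the charts pull back to a
locally free sheaf $\sV$ on $T$, which comes with a map $\sV\to\Omega^1_T$. We divide
all intersection numbers on $T$ by the factor $e$ with $g_*[T]=e\beta$. Then by
definition $c_2(\sV)=c_2\cdot\beta$ and $c_1(\sV)^2=c_1^2\cdot\beta$.

Degrees with respect to $g^*A$ can be computed on the preimage of a general $C$, and
Harder-Narasimhan filtrations on curves are compatible with finite pullbacks. So the
bound $\deg\sF\leq(\rank\sF+1)\lambda$ holds for all $\sF\subset\sV$, and all
quotients of $\sV$ have non-negative degree.

The map $\sV\to\Omega^1_T$ makes $\sE=\sV\oplus\sO_T$ into a Higgs bundle. Let
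$\sW\subset\sE$ be a Higgs subsheaf with image $\sF$ in $\sV$. If
$\sW\cap\sO_T\neq 0$, then $\deg\sW\leq\deg\sF\leq\lambda\cdot\rank\sW$. Otherwise
$\sW\simeq\sF$ lies in the kernel of $\sV\to\Omega^1_T$. Over $C$ this kernel is the
pullback of the conormal bundle of $S$, hence $\deg\sW\leq 0$. So all Higgs subsheaves
of $\sE$ have slope at most $\lambda$, and all quotients have non-negative slope.

Let $A'=g^*A+\delta A_0$, with $A_0$ ample on $T$. The $A_0$-degrees of subsheaves of
$\sE$ are bounded from above. Hence, refining the Harder-Narasimhan filtration, we
obtain a filtration of $\sE$ with $A'$-stable Higgs quotients $\sW_i$, whose slopes
$\mu_i$ lie in $[-C\delta,\lambda+C\delta]$ for some $C$ independent of $\delta$.
Write $r_i=\rank\sW_i$. By (\ref{simpson}) and by the Hodge index theorem
$$
2c_2(\sE)-c_1(\sE)^2\geq-\sum_i\frac{c_1(\sW_i)^2}{r_i}
\geq-\frac{\sum_ir_i\mu_i^2}{A'^2}
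\geq-\frac{\lambda\cdot c_1(\sE)\cdot A'+O(\delta)}{A'^2},
$$
and it remains to let $\delta$ go to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chern}]
For $H$ ample and for a small rational $\epsilon>0$ put
$$
A=K_X+\epsilon H,\quad\beta=A^{m-2}\cdot H_1\cdots H_{n-m}\quad\mbox{and}\quad
d_\epsilon=A^2\cdot\beta .
$$
By \ref{slope} a subsheaf $\sF\subset\Omega^{[1]}_X$ of rank $r$ satisfies
\begin{equation}\label{ratio}
\frac{\deg\sF}{r+1}\leq\frac{\min\{r,m\}}{m(r+1)}\cdot d_\epsilon
\leq\frac{d_\epsilon}{m+1}.
\end{equation}
Let $\lambda_\epsilon\geq 0$ be the maximum of the left hand side. Since
$K_X\cdot A\cdot\beta\leq d_\epsilon$, Lemma \ref{higgs} gives
$(2c_2-c_1^2)\cdot\beta\geq-\lambda_\epsilon$. In the limit
\begin{equation}\label{limit}
(2c_2-c_1^2)\cdot K_X^{m-2}\cdot H_1\cdots H_{n-m}
\geq-\limsup_{\epsilon\to 0}\lambda_\epsilon\geq-\frac{d_0}{m+1},
\end{equation}
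where $d_0=K_X^m\cdot H_1\cdots H_{n-m}$. This is (\ref{langer}).

Assume now that $m<\nu$. Then $d_0$ and $d'=K_X^{m+1}\cdot H_2\cdots H_{n-m}$ are
positive. For $r\neq m$ the middle coefficient in (\ref{ratio}) is strictly smaller
than $\frac1{m+1}$. For $r=m$, Theorem \ref{slope} in dimension $m+1$ shows that
$$
(A-c_1(\sF))\cdot A^m\cdot H_2\cdots H_{n-m}\geq\frac{d'}{m+1}.
$$
Choose $c>0$ such that $cH_1-A$ is ample for all small $\epsilon$. By (\ref{psef}) the
class $A-c_1(\sF)$ is non-negative on products of ample divisors. So we may replace
one of the factors of $A^m$ by $cH_1$, and we find
$$
\deg\sF\leq d_\epsilon-\frac{d'}{c(m+1)} .
$$
Therefore the second inequality in (\ref{limit}) is strict.
\end{proof}

\end{document}
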